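\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{lem}[mydef]{Lemma}
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{cor}[mydef]{Corollary}
\newtheorem{question}[mydef]{Question}
\newtheorem{defin}[mydef]{Definition}
\newtheorem{fact}[mydef]{Fact}
\numberwithin{equation}{section}

\newcommand{\ba}{\bar{a}}
\newcommand{\bb}{\bar{b}}
\newcommand{\bc}{\bar{c}}
\newcommand{\bd}{\bar{d}}
\newcommand{\be}{\bar{e}}
\newcommand{\bw}{\bar{w}}
\newcommand{\bx}{\bar{x}}
\newcommand{\by}{\bar{y}}
\newcommand{\bz}{\bar{z}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\nf}{\downarrow}
\newcommand{\Lw}{L_{\omega_1,\omega}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bE}{\mathbf{E}}
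\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cH}{\mathcal{H}}

\title{Categoricity with no maximal models revisited}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that a complete sentence of $\Lw$ with no maximal models that is categorical in one cardinal $\mu \ge \aleph_\omega$ is categorical in every uncountable cardinal. This settles Shelah's categoricity conjecture for such sentences, with the optimal threshold. The proof shows that an atomic class is excellent exactly when its models of size less than $\aleph_\omega$ embed into Ehrenfeucht-Mostowski models over ordinals. As an application, the good $\aleph_0$-frame of a tame $\omega$-stable atomic class with amalgamation is weakly successful, which answers a question of Boney and Vasey for these frames.
\end{abstract}

\maketitle

\tableofcontents

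\section{Introduction}

A good frame \cite[Chapter II]{shbook} is a forking calculus for the models of one fixed size in an abstract elementary class (AEC). Frames are built in order to be extended: once forking reaches longer types and larger models, it can move categoricity from one cardinal to another. The prototype is Shelah's work on $\Lw$ \cite{sh87a, sh87b}. The models of a complete sentence can be viewed as the atomic models of a first-order theory. If this class is $\omega$-stable, nonsplitting is a good $\aleph_0$-frame on it, and if the class is \emph{excellent}, the frame extends all the way. Shelah proved in ZFC that an excellent class categorical in one uncountable cardinal is categorical in all of them.

The problem is to obtain excellence. Shelah derived it from categoricity in every $\aleph_n$, assuming $2^{\aleph_n} < 2^{\aleph_{n+1}}$ for all $n$. His categoricity conjecture asks for a transfer from a \emph{single} cardinal: categoricity in some $\mu \ge \beth_{\omega_1}$ should imply categoricity in all $\mu \ge \beth_{\omega_1}$. Shelah and Villaveces \cite{shvi} began the study of this problem for classes with no maximal models, using GCH and diamonds, and Shelah and Vasey \cite{multidim} obtained an eventual transfer under hypotheses of the same kind. A recent preprint \cite{oai-ev} proves the eventual form of the conjecture in ZFC for all AECs, that is, the transfer above some threshold. Its companion \cite{oai-ch} shows that for general AECs the conjectured threshold is not provable in ZFC.

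Boney and Vasey \cite{bv} replaced set theory by tameness. They extended any good frame in a tame AEC with amalgamation to larger models and to independent sequences. They asked whether such a frame must be weakly successful, which is what is needed to extend it to the types of models. For categorical frames the answer is positive under the weak diamond \cite{two-frames}.

Let us describe the obstacle common to both problems. When excellence fails, some independent system of countable models can be completed in two incompatible ways. The usual arguments turn this into a bad uncountable model by guessing embeddings in advance, and they use a guessing principle at each cardinal on the way up. We show that no guessing is needed.

\begin{thm}\label{main-thm}
Let $\psi$ be a complete sentence of $\Lw$ with no maximal models. If $\psi$ is categorical in some $\mu \ge \aleph_\omega$, then $\psi$ is categorical in every uncountable cardinal.
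\end{thm}

The threshold cannot be lowered. For each $k$, an example of Hart and Shelah \cite{hs} has no maximal models and is categorical exactly in the infinite cardinals up to $\aleph_k$, see \cite{bk}. Theorem \ref{main-thm} is a consequence of the following characterization, also a theorem of ZFC.

\begin{thm}\label{char-thm}
The following are equivalent for an atomic class $K$.
\begin{enumerate}
\item\label{c-exc} $K$ is excellent.
\item\label{c-em} There is a countable Ehrenfeucht-Mostowski blueprint $E$ for $K$ such that every model of size less than $\aleph_\omega$ embeds elementarily into $E(\alpha)$ for some ordinal $\alpha$.
\item\label{c-tame} $K$ is $\omega$-stable, has amalgamation, and is $\aleph_0$-tame.
\end{enumerate}
\end{thm}

The content is that (\ref{c-em}) implies (\ref{c-exc}). To an $\omega$-stable atomic class $K$ we attach an atomic class $K^P$ of pairs of models, and we iterate this for as long as $\omega$-stability persists. We show that if it always persists then $K$ is excellent. We then show that (\ref{c-em}) makes it persist. A failure gives, by Baire category, a bad system of size $\aleph_1$. Stacking copies of that system gives a model of size $\aleph_n$, and an embedding of this model as in (\ref{c-em}) reflects to an impossible embedding of the bad system.

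Several ingredients come from earlier work. Independent systems, full models, and their calculus are Shelah's \cite{sh87b}. The class $K^P$ is an analog of Poizat's belles paires \cite{poizat}, and the device of treating systems as the objects of a new class is used in \cite{multidim}. Lemma \ref{lifting} copies a tuple into a face of a system, an idea of Bays, Hart, Hyttinen, Kes\"al\"a, and Kirby \cite{bhhkk}; their argument uses a closure operator, which is not available here. The case $m = 0$ of Theorem \ref{generic} is close to the theorem of Baldwin, Laskowski, and Shelah \cite{bls} that an $\aleph_1$-categorical atomic class with a large enough model is $\omega$-stable, and its proof uses their limit types.

We do not prove the conjecture for all sentences, and we answer the question of \cite{bv} only for the frames of atomic classes. The following are not settled here.

\begin{question} \
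\begin{itemize}
\item Does the categoricity conjecture hold in ZFC for sentences that have maximal models?
\item Is a categorical good frame in a tame AEC with amalgamation always weakly successful in ZFC?
\end{itemize}
\end{question}

The paper is organized as follows. Section \ref{prelim} recalls the basic theory of atomic classes and Section \ref{systems} sets up independent systems. Section \ref{pairs} derives excellence from the stability of iterated pairs, and Section \ref{em} derives that stability from embeddings into Ehrenfeucht-Mostowski models. Section \ref{applications} gives the applications to frames and to categoricity.

\section{Preliminaries}\label{prelim}

\subsection{Atomic classes}

We assume some familiarity with \cite{baldwin}. An \emph{atomic class} is the class $K$ of atomic models of a complete theory in a countable language, ordered by $\prec$. We always assume that it has an uncountable member. After an expansion by definitions, the models of a complete sentence with an uncountable model form an atomic class \cite[Chapter 6]{baldwin}, and ``no maximal models'' refers to this ordering.

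All models and sets are atomic and all tuples are finite. We write $S(A)$ for the set of types $\tp(\ba/A)$ such that $A\ba$ is atomic, and $\ba \equiv_A \bb$ for equality of types. Types over finite sets are isolated. Every countable set lies in a countable model, and any finite elementary map between countable models extends to an isomorphism. For countable $A$, the types in $S(A)$ of a given arity form a dense $G_\delta$ subset of the Stone space.

\begin{defin}
A countable set $A$ is \emph{good} if $S(A)$ is countable. $K$ is \emph{$\omega$-stable} if its countable model is good.
\end{defin}

If $A$ is good then so is $A\ba$, and the isolated types over $A$ are dense, so there is a prime model over $A$. The \emph{conjugates} of $p \in S(A)$ are its images under elementary permutations of $A$. They all have the same Cantor-Bendixson rank. Hence there is a finite $\bb \subseteq A$, called a \emph{base} of $p$, such that no other conjugate of $p$ agrees with $p$ on $\bb$.

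\subsection{Independence and fullness}

In this subsection $K$ is $\omega$-stable. Let $M$ be countable and let $p \in S(M)$ have base $\bb$. By homogeneity $p$ does not split over $\bb$. So for any set $B \supseteq \bb$ we can define $p|B \in S(B)$ by putting $\phi(\bx,\bc) \in p|B$ when $\phi(\bx,\bc') \in p$ for some $\bc' \equiv_{\bb} \bc$ in $M$. If $N \succ M$ is countable, then $p|N$ is the image of $p$ under any isomorphism $M \to N$ fixing $\bb$, so $\bb$ is also a base of $p|N$. By L\"owenheim-Skolem, every type over an uncountable model $N$ has the form $p|N$ as well, and we again call $\bb$ a base.

\begin{defin}
For $A \subseteq B$, write $C \nf_A B$ if the type of each tuple from $B$ over each finite subset of $AC$ is realized in $A$.
\end{defin}

For a model $M$, $C \nf_M B$ says that $\tp(\bc/B) = \tp(\bc/M)|B$ for all $\bc \in C$.

\begin{fact}[Symmetry, see {\cite[Chapter 19]{baldwin}}]\label{symmetry}
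If $M$ is a model contained in $B$ and in $C$, then $C \nf_M B$ if and only if $B \nf_M C$. In particular, if $p$ has a base in $M$ and $B \supseteq M$, then the restriction of $p|B$ to any finite set is realized in $M$.
\end{fact}

\begin{lem}\label{heirs}
Let $A$ be good.
\begin{enumerate}
\item Every $p \in S(A)$ extends to any model containing $A$, and does not split over some finite subset of $A$.
\item If $\emptyset \nf_A B$, then every $C \supseteq A$ has a copy $C'$ over $A$ with $C' \nf_A B$. The type of $C'$ over $B$ is unique. If $\bc \in C'$ and $\tp(\bc/A)$ does not split over $\bb$, then neither does $\tp(\bc/B)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), $p$ is realized in a model containing $A$, so it extends to a type $q$ over the prime model over $A$. The prime model embeds over $A$ into any model $N \supseteq A$, and we take $q|N$. Let $\be$ be a base of $q$ and let $\bb \subseteq A$ isolate $\tp(\be/A)$. Tuples from $A$ with the same type over $\bb$ have the same type over $\be$, so $p$ does not split over $\bb$.

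For (2), let $\bc \in C$ and let $\tp(\bc/A)$ not split over $\bb$. For $\bd \in B$, give $\bc\bd$ the type of $\bc\bd'$, where $\bd' \in A$ and $\bd' \equiv_{\bb} \bd$. Each finite part of the result is a copy of a part of $C$, so the result is consistent and atomic. Independence leaves no other choice.
\end{proof}

\begin{defin}
A model $N$ is \emph{full over} $A \subseteq N$ if for all $q \in S(N)$ and $\ba \in N$, the restriction of $q$ to $A\ba$ is realized in $N$.
\end{defin}

Fullness passes to subsets of $A$. Realizing all types $\omega$ times gives a countable model full over any given countable set. By Lemma \ref{heirs}, a model that is full over a good set $A$ realizes all types over all the sets $A\ba$. Back and forth now gives:

\begin{lem}\label{full-uniq}
Let $N$ and $N'$ be countable and full over the good sets $A$ and $A'$. Any elementary map $A\ba \to A'\ba'$ taking $A$ onto $A'$ extends to an isomorphism $N \to N'$.
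\end{lem}

Once the sets involved are named by predicates, independence and fullness are expressible in $\Lw$. So they hold in a structure if and only if they hold in a club of its countable substructures. The same is true of the notions in the next section, and we use this freely to reduce to the countable case.

\section{Independent systems}\label{systems}

Throughout this section, $K$ is $\omega$-stable.

\begin{defin}
Let $I$ be a downward closed family of subsets of $m < \omega$. A \emph{system} indexed by $I$ is a family $\bM = \seq{M_s : s \in I}$ of models with atomic union such that:
\begin{enumerate}
\item $M_s \prec M_t$ whenever $s \subseteq t$.
\item (Projection) For every $i < m$ and all tuples $\ba_s \in M_s$ ($s \in I$), there are $\ba_s' \in M_{s \setminus \{i\}}$ with the same joint type such that $\ba_s' = \ba_s$ whenever $i \notin s$.
\end{enumerate}
It is an \emph{$m$-system} if $I = \mathcal{P}(m)$. If $I$ consists of the proper subsets of $m$, its union is an \emph{$m$-crown}. We write $\partial M_s := \bigcup_{t \subsetneq s} M_t$ for the \emph{boundary} of the vertex $M_s$, and $M^s := \bigcup_{t \not\supseteq s} M_t$.
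\end{defin}

Projection gives $M_s \cap M_t = M_{s \cap t}$, so an $m$-system is determined by its top $M_m$ and its faces $P_i := M_{m \setminus \{i\}}$. Projecting in all directions outside $s$ gives
\begin{equation}\label{indep}
M_s \nf_{\partial M_s} M^s.
\end{equation}
The next lemma is a converse, and is a form of Shelah's Tarski-Vaught lemma.

\begin{lem}[Adding a vertex]\label{vertex}
Let $\seq{M_s : s \in I}$ be a countable system with union $B$, and let $t \notin I$ have all its proper subsets in $I$. Then $\emptyset \nf_{\partial M_t} B$. Let $M_t \supseteq \partial M_t$ be a countable model with $M_t \nf_{\partial M_t} B$. If $\partial M_t$ is good, or if $I$ contains only subsets of $t$, then $\seq{M_s : s \in I \cup \{t\}}$ is a system.
\end{lem}
\begin{proof}
The first claim follows by projecting in the directions outside $t$. Now fix $i$ and tuples $\ba_s$. If $I$ contains only subsets of $t$, we may assume $i \in t$. Project the $\ba_s$ for $s \in I$. Their images lie in the model $M_{t \setminus \{i\}}$, and we can choose $\ba_t'$ there.

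Assume $\partial M_t$ is good. If $i \notin t$, pick $\bb \subseteq \partial M_t$ over which $\tp(\ba_t/B)$ does not split. Projecting in the old system fixes $\bb$, so it preserves types over $\ba_t$.

Let $i \in t$. Take $M' \prec M_t$ prime over $\partial M_t$, a base $\be$ of $q := \tp(\ba_t/M')$, and $\bb \subseteq \partial M_t$ isolating $\tp(\be/\partial M_t)$. Let $\bc$ list $\bb$ and the $\ba_s$ for $s \in I$. The type of $\bc$ over $\ba_t\be\bb$ is realized in $\partial M_t$. Hence $\tp(\be/\bb)$ implies $\tp(\be/\bc)$, and $\ba_t$ realizes $q|\be\bc$. Project $\bc$ to $\bc'$; the image $\bb'$ of $\bb$ lies in $M_{t \setminus \{i\}}$. Pick $\be'$ in this model with $\be'\bb' \equiv \be\bb$, so that $\be'\bc' \equiv \be\bc$. Let $q'$ be the copy of $q$ with base $\be'$. By Fact \ref{symmetry}, some $\ba_t' \in M_{t \setminus \{i\}}$ realizes $q'|\be'\bc'$, as needed.
\end{proof}

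\begin{defin}
$K$ is \emph{$r$-good} if every countable $m$-crown with $1 \le m \le r$ is good. It is \emph{excellent} if it is $r$-good for all $r$.
\end{defin}

Shelah defines systems by (\ref{indep}), stated in terms of nonsplitting. By Lemmas \ref{heirs} and \ref{vertex} and induction on the dimension, the two definitions of excellence agree.

\begin{fact}[\cite{sh87b}, see also {\cite[Part 4]{baldwin}}]\label{shelah} \
\begin{enumerate}
\item If $K$ is $r$-good, $\|M\| < \aleph_r$, and $M\ba$ is atomic, then there is a primary model over $M\ba$. It has size $\|M\|$ and embeds over $M\ba$ into every model containing $M\ba$.
\item If $K$ is excellent, then it has arbitrarily large models and amalgamation, its Galois types are the syntactic types, and categoricity in one uncountable cardinal implies categoricity in all of them.
\end{enumerate}
\end{fact}

An uncountable model $N$ is \emph{saturated} if it realizes every type over every smaller submodel. Such an $N$ is full over its smaller submodels.

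\begin{lem}\label{saturated}
If $K$ is $k$-good, $k \ge 1$, then any two saturated models of size $\aleph_k$ are isomorphic. The union of a chain of at most $\aleph_k$ such models is saturated.
\end{lem}
\begin{proof}
The first claim is a back and forth using Fact \ref{shelah}.(1). For the second, let $N$ be the union, $p \in S(N)$, and let $M \prec N$ be smaller. Some member $N'$ of the chain contains a base of $p$. Enlarge $M$ so that it contains this base, $M' := M \cap N'$ is a model, and $M \nf_{M'} N'$. By symmetry, a realization of $p|M'$ in $N'$ realizes $p|M$.
\end{proof}

\begin{defin}
For $m$-systems $\bM$ and $\bN$, write $\bM \le \bN$ if $M_s \prec N_s$ and $M_s \nf_{\partial M_s} N^s$ for all $s$. Write $\bM * \bN$ for the family with $M_s$ at $s$ and $N_s$ at $s \cup \{m\}$. A system is \emph{full} if each $M_s$ is full over $\partial M_s$.
\end{defin}

The relation $\le$ is transitive. By (\ref{indep}), $\bM \le \bN$ holds whenever $\bM$ is an elementary substructure of $\bN$ in the language naming the faces, and also whenever $\bM * \bN$ is a system.

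\begin{lem}\label{star}
If $K$ is $m$-good and $\bM \le \bN$ are $m$-systems, then $\bM * \bN$ is an $(m+1)$-system.
\end{lem}
\begin{proof}
We may assume both are countable. Go through the $s \subseteq m$ by increasing size, adding $M_s$ and then $N_s$ by Lemma \ref{vertex}. The required independence holds for $M_s$ by hypothesis, and for $N_s$ by (\ref{indep}) in $\bN$. All boundaries but the last are crowns of dimension at most $m$.
\end{proof}

\begin{lem}\label{full-sys} \
\begin{enumerate}
\item\label{fs-ext} Let $\bN$ and $\bN'$ be countable systems with the same index family, all of whose boundaries are good. Any compatible family of isomorphisms $N_s \to N_s'$ has an elementary union. If such a family is given on a downward closed set of indices, and the other vertices are full over their boundaries, then it extends to all indices.
\item\label{fs-exist} If $K$ is $m$-good, every countable $m$-system has a countable full $\le$-extension.
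\item\label{fs-type} If $K$ is $m$-good, $\bN, \bN' \ge \bM$ are countable full $m$-systems, and $\ba \in M_m$, then some isomorphism $\bN \to \bN'$ fixes $\ba$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (\ref{fs-ext}) is proved one vertex at a time, using (\ref{indep}) and Lemmas \ref{heirs} and \ref{full-uniq}.

For (\ref{fs-exist}), start from $\bM$ and add the vertices $N_s$ of $\bM * \bN$ by increasing size of $s$. Take $N_s$ full over $M_s \cup \partial N_s$ and independent over this set from everything built so far. Except at the last step, this set is a crown of dimension at most $m$.

For (\ref{fs-type}), choose tuples $\ba_s \in M_s$ from the top down so that $\ba_m = \ba$ and $\tp(\ba_s/\partial M_s)$ does not split over $\bigcup_{t \subsetneq s} \ba_t$. The types of $\ba_s$ over $\partial N_s$ and over $\partial N_s'$ are both given by Lemma \ref{heirs}.(2). So an isomorphism $\partial N_s \to \partial N_s'$ fixing the earlier tuples stays elementary when extended by the identity on $\ba_s$. Now proceed as in (\ref{fs-ext}).
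\end{proof}

\begin{defin}\label{system-type}
Assume $K$ is $m$-good, $\bM$ is an $m$-system, and $\ba \in M_m$. Take a countable $\bM' \le \bM$ containing $\ba$ and a countable full $\bN \ge \bM'$. The \emph{system type} of $\ba$ is the isomorphism type of $(\bN, \ba)$. We let $K^{[m]}$ be the class of full $m$-systems, with predicates for the faces and for the system types.
\end{defin}

By Lemma \ref{full-sys}, system types are well defined and are preserved by $\le$. In the countable full system they are the orbits of the automorphism group. Hence that system is atomic in the expanded language, $K^{[m]}$ is the class of atomic models of its theory, and $\prec$ on $K^{[m]}$ coincides with $\le$. Note that tuples have system types even when $\bM$ is not full. This matters because our Ehrenfeucht-Mostowski models need not be full.

\section{Stable pairs give good crowns}\label{pairs}

For $\omega$-stable $K$, let $K^P := K^{[1]}$. Its models are the \emph{full pairs} $(N,M)$, where $N$ is full over $M \prec N$, and we call its types \emph{pair types}. In a countable full pair, two tuples have the same pair type if and only if their types over $M$ are conjugate. We have $(N,M) \prec (N',M')$ if and only if $N \prec N'$, $M \prec M'$, and $N \nf_M M'$.

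\begin{defin}
Let $K^{(0)} := K$, and let $K^{(m+1)} := (K^{(m)})^P$ if $K^{(m)}$ is $\omega$-stable. We say that $K$ is \emph{$r$-stable} if $K^{(m)}$ is defined and $\omega$-stable for all $m < r$.
\end{defin}

A model of $K^{(r)}$ amounts to a model of $K$ with submodels $P_0, \ldots, P_{r-1}$, since these determine the other predicates. Our goal in this section is:

\begin{thm}\label{structure}
If $K$ is $r$-stable, then $K$ is $r$-good and $K^{(r)} = K^{[r]}$.
\end{thm}

\subsection{Permuting the predicates}

\begin{lem}\label{parts}
Let $K$ be $\omega$-stable and let $(N,M) \in K^P$ be countable. Any type over $M$ is realized in $M'$, and any type over $N$ is realized in $N'$, for some countable $(N',M') \succ (N,M)$.

Consequently, if $K^P$ is $\omega$-stable and $(N',M')$ is full over $(N,M)$ in $K^P$, in any cardinality, then $M'$ is full over $M$ and $N'$ is full over $N$.
\end{lem}
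\begin{proof}
Realize the type over $M$ in some $M' \succ M$ with $M' \nf_M N$, and take $N'$ full over $N \cup M'$. For a type over $N$, keep $M' = M$. For the consequence, reduce to the countable case. By the first part, a type over $M'$ or over $N'$ extends to a $K^P$-type over $(N',M')$, of a tuple in the corresponding part. Realize the restriction of that type to $N\ba$.
\end{proof}

\begin{lem}\label{transpose}
If $K$ is $r$-stable, then $K^{(r)}$ is closed under permuting $P_0, \ldots, P_{r-1}$.
\end{lem}
\begin{proof}
It is enough to treat adjacent transpositions, and hence $r = 2$. As the countable model of $K^{(2)}$ is unique, it suffices to build one that remains a model when transposed.

A \emph{square} consists of countable models $M_0 \prec M_1, M_2 \prec M_3$ such that each of the four inclusions is a full pair and $M_1 \nf_{M_0} M_2$. By symmetry, both $(M_1,M_0) \prec (M_3,M_2)$ and $(M_2,M_0) \prec (M_3,M_1)$ in $K^P$. Squares exist by Lemma \ref{parts}. To \emph{enlarge $M_2$}, take a countable $(M_3',M_2')$ full over $(M_3,M_2)$ in $K^P$. By Lemma \ref{parts}, $(M_0,M_1,M_2',M_3')$ is again a square.

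{\bf Claim:} In the pair $(M_3',M_1)$, we have $M_3 \nf_{M_2} M_2'$ in the sense of $K^P$.

{\bf Proof of Claim:} Let $\bd \in M_2'$. By symmetry in $K$, $\tp(\bd/M_3)$ has a base $\bb \subseteq M_2$. An automorphism of $(M_3,M_1)$ fixing $\bb$ fixes this type, so it fixes the pair type of $\bd$ over $M_3$. That pair type therefore does not split over $\bb$. So $M_2' \nf_{M_2} M_3$ in $K^P$, and we apply symmetry in $K^P$.

Now enlarge $M_2$ and $M_1$ alternately, obtaining squares $(M_0, M_1^k, M_2^k, M_3^k)$ for $k \le \omega$, with unions at $\omega$. Work in $K^P$ with the predicate $M_2^\omega$. By the claim with $1$ and $2$ exchanged, $M_3^k \nf_{M_1^k} M_1^{k+1}$ for all $k$, so $M_3^k \nf_{M_1^k} M_1^\omega$. Let $p(\bx,\by)$ be a type over $M_1^\omega$ whose $\bx$-part is realized by $\ba \in M_3^\omega$. Choose a step $k$ that enlarges $M_2$, with $\ba \in M_3^k$ and a base of $p$ in $M_1^k = M_1^{k+1}$. Some $\ba' \in M_3^{k+1}$ has $\ba\ba'$ realizing $p|M_1^{k+1}$, and then $\ba\ba'$ realizes $p$. Thus $(M_3^\omega,M_2^\omega)$ is full over $(M_1^\omega,M_0)$. The same holds with $1$ and $2$ exchanged.
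\end{proof}

\subsection{Lifting automorphisms}

The next lemma is the key step. In it, $Q$ is a set definable without parameters. We say that $\bc \in Q$ \emph{isolates} $\ba$ in a pair if every tuple with the same pair type as $\ba$ over $\bc$ has the same pair type over all of $Q$.

\begin{lem}\label{lifting}
Let $K$ be $\omega$-stable and let $(N,F)$ be a countable full pair in which every tuple is isolated by a tuple from $Q = Q(N)$. Let $\Gamma$ be the group of permutations $g$ of $Q$ such that $g \cup \id_F$ is an elementary map. Then every $g \in \Gamma$ extends to an automorphism of $N$ over $F$.
\end{lem}
\begin{proof}
For any $F^- \prec F$, the pair $(N,F^-)$ is full, hence isomorphic to $(N,F)$. We first observe the following about it.
\begin{itemize}
\item[$(*)$] If $\bc_1$ isolates $\ba$, $g \in \Gamma$, and $\ba\, g(\bc_1)$ has the same pair type as $\ba\bc_1$, then $\ba\, g(\bc)$ has the same pair type as $\ba\bc$ for all $\bc \in Q$.
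\end{itemize}
Indeed, some automorphism $h$ of $N$ over $F$ agrees with $g$ on $\bc_1\bc$. Then $h^{-1}(\ba)$ has the same pair type as $\ba$ over $\bc_1$, hence over $\bc$. Now apply $h$.

Fix $\be \in N$. We will find $\bc_1 \in Q$ such that
\begin{equation}\label{open}
\be\, g(\bc) \equiv_F \be\bc \quad \text{for all } \bc \in Q \text{ and all } g \in \Gamma \text{ fixing } \bc_1.
\end{equation}
A \emph{mirror} is a triple $(F^-,\be^*,\bc_1)$ such that $F$ is full over $F^- \prec F$, $\be^* \in F$, $\be^* \equiv_{F^-} \be$, and $\bc_1$ isolates $\be\be^*$ in $(N,F^-)$.

{\bf Claim 1:} If $(F^-,\be^*,\bc_1)$ is a mirror, $g \in \Gamma$, and $\be\, g(\bc_1) \equiv_F \be\bc_1$, then $\be\, g(\bc) \equiv_{F^-} \be\bc$ for all $\bc \in Q$.

{\bf Proof of Claim 1:} By fullness, pick $\bc^* \in F$ with $\be^*\bc^* \equiv_{F^-} \be\bc$. Then $\bc^* \in Q \cap F$, so $g$ fixes it. The statement that $\be\bc$ and $\be^*\bc^*$ have the same type over $F^-$ is part of the pair type of $\be\be^*\bc\bc^*$ in $(N,F^-)$. By $(*)$ it remains true with $g(\bc)$ in place of $\bc$. This proves the claim.

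Fix a mirror $(F^-,\be^*,\bc_1)$ such that $F^-$ contains a base of $\tp(\be/F)$. Enlarge $\bc_1$ so that it also isolates $\be$ in $(N,F)$. Let $g \in \Gamma$ fix $\bc_1$.

{\bf Claim 2:} If $\bc \in Q$ and $\be\bc \nf_{F^-} F$, then $\be\, g(\bc) \equiv_F \be\bc$.

{\bf Proof of Claim 2:} By $(*)$ in $(N,F)$, the two types over $F$ are conjugate. By Claim 1 they agree on $F^-$, which contains a base of $\tp(\be\bc/F)$. So they are equal.

To prove (\ref{open}), we move the mirror so that it captures a given $\bd \in F$. Let $\bb_1 \subseteq F$ be a base of $\tp(\be\bc_1/F)$. Let $\bb \subseteq F^-$ contain bases of $\tp(\be/F)$ and of $q := \tp(\bb_1/F^-)$. By Fact \ref{symmetry}, some $\bb_1' \in F^-$ realizes $q|\bb\bd$. Pick $\bd' \in F^-$ with $\bd' \equiv_{\bb} \bd$. Then $\bb_1\bd' \equiv_{\bb} \bb_1'\bd$, so an automorphism of $F$ over $\bb$ sends $\bb_1\bd'$ to $\bb_1'\bd$. It fixes $\tp(\be/F)$, so it extends to an automorphism $\sigma$ of $(N,F)$ fixing $\be$.

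The type of $\be\,\sigma(\bc_1)$ over $F$ has base $\bb_1' \subseteq F^-$. By Claim 2, $\be\, g\sigma(\bc_1) \equiv_F \be\,\sigma(\bc_1)$. So Claim 1 applies to the mirror $(\sigma[F^-],\sigma(\be^*),\sigma(\bc_1))$. As $\bd \in \sigma[F^-]$, we get $\be\, g(\bc) \equiv_{\bd} \be\bc$ for all $\bc \in Q$. This proves (\ref{open}).

Finally, let $g \in \Gamma$ be arbitrary. We extend $g \cup \id_F$ by back and forth. Suppose it remains elementary after adding $\be \mapsto \be'$, and let $a \in N$. Take $\bc_1$ as in (\ref{open}) for the tuple $\be a$. Some automorphism $h$ of $N$ over $F$ sends $\be\bc_1$ to $\be'\, g(\bc_1)$. Then $h^{-1}g \in \Gamma$ fixes $\bc_1$. Applying $h$ to (\ref{open}) gives $\be'\, h(a)\, g(\bc) \equiv_F \be a \bc$ for all $\bc \in Q$, so we may add $a \mapsto h(a)$. The back step is the same with $g^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{structure}}

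We argue by induction on $r$, for all $K$ at once. The case $r = 1$ holds by definition, so let $r \ge 2$. Put $D := K^{(r-1)} = K^{[r-1]}$, and let $(N,F)$ be the countable model of $K^{(r)} = D^P$. Let $Q := P_0 \cup \ldots \cup P_{r-2}$ and $A := Q \cup F$.

\emph{Step 1: $(N,F)$ is a full $r$-system.} It is a system by Lemma \ref{star}. By Lemma \ref{transpose}, each face is a model of $K^{(r-1)}$, so all vertices below the top are full over their boundaries. For the top, let $q$ be a $K$-type over $N$ with base $\bb$, and let $\ba \in N$. Replacing the top $N$ by a countable model full over $N$ gives a full $(r-1)$-system which is a $\le$-extension, hence an elementary extension in $D$. Let $\bc$ realize $q$ there. Some $\bc' \in N$ has the same $D$-type as $\bc$ over $F\ba\bb$. For each $\bd \in F$, this $D$-type says that the tuple realizes $q|Q\ba\bb\bd$. So $\bc'$ realizes $q$ over $A\ba$.

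\emph{Step 2: every elementary permutation $g$ of $A$ preserving the faces extends to $N$.} The restriction of $g$ to $F$ is a $D$-automorphism, so it extends to $(N,F)$ by Lemma \ref{full-uniq} in $D$. Hence we may assume that $g$ is the identity on $F$. The set $Q$ is an $(r-1)$-crown, so it is good. By Lemma \ref{full-uniq} in $K$, the restriction of $g$ to $Q\bd$ extends to $N$ for each $\bd \in F$. Thus $g$ is $D$-elementary.

It remains to check the hypothesis of Lemma \ref{lifting} for $D$. By Lemma \ref{transpose}, we may list $F$ as the first predicate. Then $(N,F)$ is a model of $(K^P)^{(r-1)}$. By the induction hypothesis for $K^P$, it is a full $(r-1)$-system in $K^P$, and its boundary $Q$ is good in $K^P$. Given $\ba \in N$, let $\bc$ be a base of the $K^P$-type of $\ba$ over $Q$. If $h$ is an automorphism of the whole structure fixing $\bc$, then $\ba$ and $h(\ba)$ have the same $K^P$-type over $Q$. By Lemma \ref{full-uniq} in $K^P$, an automorphism of the whole structure fixing $Q$ pointwise sends $\ba$ to $h(\ba)$. So $\bc$ isolates $\ba$.

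\emph{Step 3: $A$ is good.} Realize a given $p \in S(A)$ in a countable model $N_1$ full over $A$. With the faces $P_0, \ldots, P_{r-2}$, this is a model of $D$, and $F \prec N_1$ in $D$. Take a countable $N_2$ full over $N_1$ in $D$. Both $(N_2,N_1)$ and $(N_2,F)$ are models of $K^{(r)}$.

Let $N_1'$ and $N_2'$ be obtained in the same way from another type $p'$. The systems $(N_2,N_1)$ and $(N_2',N_1')$ are full by Step 1. Applying Lemma \ref{full-sys}.(\ref{fs-ext}) to their first $r-1$ faces gives a map $Q(N_2) \to Q(N_2')$ that is an isomorphism on each face and is the identity on $Q$. By the same lemma, its union with $\id_F$ is elementary. By Step 2, it extends to an isomorphism $N_2 \to N_2'$, and this fixes $A$. So the countable model $N_2$ realizes every type over $A$.

\emph{Step 4: every countable $r$-crown is good.} Let $\seq{M_s : s \subsetneq r}$ be a countable system, and let $M_r$ be any countable model containing its union. Fix a nonempty $t \subsetneq r$. We add vertices $M_s'$ for $s \subsetneq r$ in a new direction, using Lemma \ref{vertex}. If $s \not\supseteq t$, let $M_s' := M_s$. If $s \supseteq t$, the boundary of the new vertex is
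$$M_s \cup \bigcup_{i \in s \setminus t} M'_{s \setminus \{i\}}.$$
This is a crown of dimension $|s \setminus t| + 1 \le r-1$, so it is good. Take $M_s'$ full over it and independent over it from everything built so far.

As in Lemma \ref{full-sys}.(\ref{fs-ext}), the isomorphism type of the new crown over the old one does not depend on $M_r$. Since $M_r$ could realize any given type, every type over the old crown extends to the new one. So if the new crown is good, so is the old one.

Perform this operation for each nonempty $t \subsetneq r$ in turn, by increasing size. The operation for $t$ makes the vertex at $t$ full over its boundary, and later operations change neither. The final system is therefore full. By Lemma \ref{full-sys}.(\ref{fs-ext}) its union is isomorphic to $A$, which is good.

Thus $K$ is $r$-good. By Step 1, $K^{(r)}$ and $K^{[r]}$ have the same countable model, so they are the same class. \qed

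\section{Ehrenfeucht-Mostowski models give stable pairs}\label{em}

Fix an atomic class $K$ and a countable blueprint $E$ for it. So $E(J) \in K$ for every linear order $J$, inclusions of orders give elementary inclusions, and each tuple is of the form $\tau(\bx)$, for one of countably many tuples of terms $\tau$ and an increasing $\bx \in J$. We call $\bx$ its \emph{support}. In the case $m = 0$ below, no stability is assumed: a $0$-system is a model, $\le$ is $\prec$, system types are types, and $K^{[0]} = K$.

\subsection{Representable systems}

\begin{defin}
An \emph{$m$-order} is a linear order $J$ with a coloring $c : J \to \mathcal{P}(m)$. Let $\bE(J)$ be the family of models
$$E_s(J) := E(\{x \in J : c(x) \subseteq s\}), \qquad s \subseteq m.$$
We call $J$ \emph{dense} if it is nonempty, has no endpoints, and has points of every color between any two points. It is \emph{thin} if it is a well-ordered sum of countable dense $m$-orders, called its \emph{blocks}. An $m$-system is \emph{representable} if it is isomorphic to some $\bM \le \bE(J)$ with $J$ thin.
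\end{defin}

If $J$ is dense, then $\bE(J)$ is a system: to project in direction $i$, move each point $x$ with $i \in c(x)$ to a nearby point of color $c(x) \setminus \{i\}$. Similarly, if $J$ is dense and $J \subseteq J'$, then $\bE(J) \le \bE(J')$. Countable dense $m$-orders are homogeneous. So if $K$ is $m$-good, the system type of $\tau(\bx)$ in a dense order depends only on $\tau$ and the colors of $\bx$.

\begin{lem}\label{coherent}
Assume $K$ is $m$-good and $J$ is a thin $m$-order. Let $\seq{X_\gamma : \gamma < \omega_1}$ be an increasing continuous chain of countable subsets of $E(J)$, and let $\ba_\gamma \in E(J)$ for limit $\gamma < \omega_1$. Then there is a stationary $S$ such that, for $\beta < \gamma$ in $S$, $\ba_\beta$ and $\ba_\gamma$ have the same system type over $X_\beta$. In particular, only countably many system types over a countable set are realized in $E(J)$.
\end{lem}
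\begin{proof}
Fix a support for each element, and let $J_\gamma$ be the union of the blocks meeting the supports of members of $X_\gamma$. Write $\ba_\gamma = \tau_\gamma(\bx_\gamma)$. Record $\tau_\gamma$, the colors of $\bx_\gamma$, and the entries of $\bx_\gamma$ that lie in $J_\gamma$. For each other entry, record the first block of $J_\gamma$ above it, or the fact that there is none. By Fodor's lemma the record is constant on a stationary set $S$. For $\beta < \gamma$ in $S$, the tuples $\bx_\beta$ and $\bx_\gamma$ have the same colored order type over $J_\beta$.
\end{proof}

\begin{lem}\label{no-order}
Assume $K$ is $m$-good and $\bE(R)$ is representable for every dense $m$-order $R$ of size $\aleph_1$. Then in a dense $m$-order, the system type of $\sigma(\bx)\tau(\by)$ depends only on $\sigma$, $\tau$, the colors, and the equalities between entries of $\bx$ and entries of $\by$.
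\end{lem}
\begin{proof}
Two ways of interleaving $\bx$ and $\by$ with the same equalities are connected by swaps of adjacent points $x \in \bx \setminus \by$ and $y \in \by \setminus \bx$. Suppose such a swap changes the system type. Take $R$ of size $\aleph_1$ with $\aleph_1$ points of each color in each interval, and with a countable subset $R_0$ having each color in each interval. Put the other entries in $R_0$ and let $x$ vary. Any two values of $x$ are separated by a value of $y$ in $R_0$. So $\bE(R)$ realizes uncountably many system types over $E(R_0)$, contradicting Lemma \ref{coherent}.
\end{proof}

\subsection{A generic chain}

Suppose $m \ge 1$ and $K$ is $m$-stable. By Theorem \ref{structure}, $K^{[m]} = (K^{(m-1)})^P$. Call a model $(N,M)$ of this class \emph{rich} if $N$ and $M$ are saturated models of $K^{(m-1)}$ of the same size. For $m = 0$, call every uncountable model rich.

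\begin{thm}\label{generic}
Assume $K$ is $m$-stable. Assume that every rich model of $K^{(m)}$ of size $\aleph_1$ is representable, and so is $\bE(R)$ for every dense $m$-order $R$ of size $\aleph_1$. Then $K^{(m)}$ is $\omega$-stable.
\end{thm}
\begin{proof}
Work in $K^{(m)}$, whose types are the system types, and suppose it is not $\omega$-stable. Fix an arity in which there are uncountably many types over a countable model $N$, and let $X(N)$ be the perfect kernel of the Polish space of these types. Say that $\phi(\bz,\bw)$ \emph{forces} $\theta(\bz,\bw')$ if every member of $X(N)$ containing the first formula contains the second. By homogeneity this depends only on $\phi$, $\theta$, and $\tp(\bw\bw')$, and not on $N$. Forcing is transitive. As $X(N)$ has no isolated points, no formula of a type $p \in X(N)$ forces all of $p$.

We build an increasing continuous chain $\seq{N_\gamma : \gamma < \omega_1}$ of countable models, and for limit $\gamma$ a type $p_\gamma \in X(N_\gamma)$, such that:
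\begin{enumerate}
\item For limit $\gamma$, $p_\gamma$ is realized by some $\ba_\gamma \in N_{\gamma+1}$.
\item\label{forced} If $\beta < \gamma$ are limits and $p_\beta \subseteq p_\gamma$, then some formula of $p_\gamma$ forces every formula of $p_\beta$.
\item If $m \ge 1$ and $\gamma$ is a successor, each of the two parts of $N_{\gamma+1}$ realizes all $K^{(m-1)}$-types over the corresponding part of $N_\gamma$.
\end{enumerate}

This is possible. The last condition is met by Lemma \ref{parts}. For (\ref{forced}), the extensions of $p_\beta$ form a closed subset of $X(N_\gamma)$. By the Baire category theorem, we can choose $p_\gamma$ outside the topological boundaries of these countably many closed sets.

This is enough. The union of the chain is rich, so we may assume it is $\le \bE(J)$ with $J$ thin. By Lemma \ref{coherent}, there is a stationary set $S$ of limits with $p_\beta \subseteq p_\gamma$ for $\beta < \gamma$ in $S$. For $\beta \in S$, let $\beta'$ be the next element of $S$, and choose $\phi_\beta(\bz,\bw_\beta) \in p_{\beta'}$ forcing all of $p_\beta$. Pass to an uncountable subset of $S$ on which $\phi_\beta = \phi$ is constant.

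Let $\beta < \gamma$ be in this subset. Then $\phi(\bz,\bw_\gamma)$ forces all of $p_{\beta'}$, and in particular it forces $\phi(\bz,\bw_\beta)$. The converse fails, since $\phi(\bz,\bw_\beta)$ does not force all of $p_{\beta'}$. Hence $\tp(\bw_\beta\bw_\gamma) \ne \tp(\bw_\gamma\bw_\beta)$.

On the other hand, by the $\Delta$-system lemma we can find such $\beta < \gamma$ with $\bw_\beta = \tau(\bx)$ and $\bw_\gamma = \tau(\by)$, where $\bx$ and $\by$ have the same colors and their common entries occupy the same positions. By Lemma \ref{no-order} the two types are equal, a contradiction.
\end{proof}

\subsection{Reflection}

We now trade one cardinal for one dimension. Below, $\cH$ is an elementary submodel of a large enough $H(\chi)$.

\begin{lem}\label{reflection}
Assume $K$ is $(m+1)$-good and the conclusion of Lemma \ref{no-order} holds for $0$-orders. Let $\bW \le \bE(J)$ with $J$ a thin $m$-order, and let $\cH$ contain $\bW$, $E$, and $J$ with its blocks. Then $(\bW \cap \cH) * \bW$ is a representable $(m+1)$-system.
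\end{lem}
\begin{proof}
By Lemma \ref{star}, $\bX := \bW * \bE(J)$ is an $(m+1)$-system. By elementarity $\bX \cap \cH \le \bX$, so $(\bX \cap \cH) * \bX$ is an $(m+2)$-system by Lemma \ref{star} again. Reading it in the direction from $\bW$ to $\bE(J)$ gives
$$(\bW \cap \cH) * \bW \le \bE(J_0) * \bE(J),$$
where $J_0 := J \cap \cH$ is a union of blocks. It remains to show that the right side is representable.

Add $m$ to the color of each point of $J \setminus J_0$. Enlarge each block by countably many new points, so that the old points are dense in the new block and the new points have every color in $\mathcal{P}(m+1)$ in each interval. This gives a thin $(m+1)$-order $J'$. Let $J_1$ be the set of its points whose color omits $m$, so that $J_1 \cap J = J_0$. View $J_0, J, J_1, J'$ as $m$-orders by forgetting $m$. It suffices to show that the models $E_s(Y)$, for $s \subseteq m$ and $Y$ one of these four orders, form an $(m+2)$-system. For then $\bE(J_0) * \bE(J) \le \bE(J_1) * \bE(J')$, and the latter is the system of the thin $(m+1)$-order $J'$.

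We use Lemma \ref{vertex}, taking $Y = J_0, J, J_1, J'$ in this order, and $s$ by increasing size for each $Y$. All boundaries but the last have dimension at most $m+1$. To check independence at $E_s(Y)$, take tuples from the earlier vertices and parameters from $E_s(Y)$. Each point $x \in J'$ has arbitrarily close points of any color in $\mathcal{P}(m)$ that belong to the same ones of $J$ and $J_1$ as $x$ does. Move each support point with $c(x) \not\subseteq s$ to such a point of color $c(x) \cap s$. This fixes the parameters and preserves the type.

The tuples now lie in the boundary of our vertex, except that when $Y = J_1$ one of them, say $\ba$, may lie in $E_s(J)$. In that case, move the support points of $\ba$ outside $J_0$ to fresh points of $J_0$, keeping the colored order type of the support of $\ba$. All other supports lie in $J_1$ and so avoid the moved points. By Lemma \ref{no-order} for $0$-orders, the type is unchanged.
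\end{proof}

\begin{thm}\label{induction}
Let $n \ge 1$. If every model of $K$ of size at most $\aleph_n$ is representable, then $K$ is $n$-stable, and hence $n$-good.
\end{thm}
\begin{proof}
We use induction on $n$. The case $n = 1$ is Theorem \ref{generic} with $m = 0$. Let $n \ge 2$, so that $K$ is $(n-1)$-stable and $(n-1)$-good. Lemma \ref{no-order} applies to $0$-orders. We prove the following by induction on $m \le n-1$:
\begin{enumerate}
\item[$(a)_m$] $\bE(R)$ is representable for every dense $m$-order $R$ of size $\aleph_{n-m}$.
\item[$(b)_m$] Every rich model of $K^{(m)}$ of size $\aleph_{n-m}$ is representable.
\end{enumerate}
For $m = n-1$ these are the hypotheses of Theorem \ref{generic}, which finishes the proof. For $m = 0$ they hold by assumption. Assume them for some $m \le n-2$, and let $k := n-m-1 \ge 1$. Each $\cH$ below has size $\aleph_k$ and contains the relevant objects, and $j := \cH \cap \omega_{k+1}$ is an ordinal.

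For $(a)_{m+1}$, let $R$ be a dense $(m+1)$-order of size $\aleph_k$. Let $R^* := R \times \omega_{k+1} \times B$, ordered lexicographically, where $B$ is a countable dense $m$-order that provides the colors. By $(a)_m$ and Lemma \ref{reflection}, $\bE(R^* \cap \cH) * \bE(R^*)$ is representable. This is the system of the $(m+1)$-order obtained from $R^*$ by adding $m$ to the colors outside $\cH$. That order contains a copy of $R$: send $x$ to a point of the right color in $\{x\} \times \{j\} \times B$ if $m \in c(x)$, and in $\{x\} \times \{0\} \times B$ otherwise. Since $R$ is dense, $\bE(R)$ is a $\le$-subsystem, so it is representable.

For $(b)_{m+1}$, let $(N,M)$ be a rich model of $K^{(m+1)}$ of size $\aleph_k$. The class $K^{(m)}$ is $k$-stable, hence $k$-good. By Lemma \ref{saturated} in $K^{(m)}$, we can build an increasing continuous chain $\seq{W_i : i < \omega_{k+1}}$ of saturated models of size $\aleph_k$ with
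$$(W_{i+1}, W_i) \cong (N,M) \quad \text{for all } i.$$
Each $W_{i+1}$ is full over $W_i$, so the union $W$ is saturated of size $\aleph_{k+1}$. If $m \ge 1$, then $W$ is full over each of its smaller submodels, so both its parts are saturated of size $\aleph_{k+1}$ by Lemma \ref{parts}. Thus $W$ is rich, and it is representable by $(b)_m$. We have $W \cap \cH = W_j$, so $(W,W_j)$ is representable by Lemma \ref{reflection}. Finally $(W_{j+1},W_j) \prec (W,W_j)$ in $K^{(m+1)} = K^{[m+1]}$, since they are full pairs with the same lower part. Hence $(N,M)$ is representable.
\end{proof}

\section{Applications}\label{applications}

\subsection{Tameness and uniqueness triples}

In an $\omega$-stable atomic class, Galois types over countable models are the syntactic types, because there are prime models over the sets $M\ba$. Nonsplitting gives a type-full good $\aleph_0$-frame $\mathfrak{s}$ on the class, see \cite[Section II.3]{shbook} and \cite{aleph0}. We use the following case of the extension theorem of Boney and Vasey.

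\begin{fact}[{\cite[Corollary 6.9]{bv}}]\label{bv-fact}
If an AEC has a good $\aleph_0$-frame, has amalgamation, and is $\aleph_0$-tame, then the frame extends to a good frame on all its infinite models.
\end{fact}

\begin{proof}[Proof of Theorem \ref{char-thm}]
By Fact \ref{shelah}, (\ref{c-exc}) implies (\ref{c-tame}). If (\ref{c-em}) holds, then every model of size less than $\aleph_\omega$ is representable, since $E(\alpha)$ embeds into $E(\alpha \times \mathbb{Q})$. So $K$ is excellent by Theorem \ref{induction}.

Assume (\ref{c-tame}). By Fact \ref{bv-fact}, $K$ has no maximal models and every $1$-type over a model is realized in an extension: take the nonforking extension of its restriction to a countable submodel containing a base. Build an increasing continuous chain $\seq{N_i : i < \beth_{\omega_1}}$ in which $N_{i+1}$ realizes all $1$-types over $N_i$, and pick $c_i \in N_{i+1} \setminus N_i$.

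Up to isomorphism there are countably many pairs $d = (p,\bb)$, where $p$ is a $1$-type over a countable model and $\bb$ is a base of $p$. For $\bb' \equiv \bb$, write $d_{\bb'}$ for the copy of $p$ with base $\bb'$. Expand the union of the chain by Skolem functions and by functions $f_d$, all preserving each $N_i$, so that $f_d(\bb',c_i)$ realizes $d_{\bb'}|N_i$ whenever $\bb' \in N_i$ has the right type. Morley's omitting types theorem gives a blueprint $E$ in which each increasing tuple of indiscernibles has the type of an increasing tuple of the $c_i$.

For $n \ge 1$, the model $E(\omega_n)$ then realizes every $1$-type over every smaller submodel. By tameness, Galois $1$-types are determined by syntactic types. So $E(\omega_n)$ is Galois saturated, and by amalgamation every model of size at most $\aleph_n$ embeds into it. This gives (\ref{c-em}).
\end{proof}

Recall that $(a,M,N)$ is a \emph{uniqueness triple} for $\mathfrak{s}$ if, for every countable $M' \succ M$, all amalgams of $N$ and $M'$ over $M$ in which $\tp(a/M')$ does not fork over $M$ are equivalent. The frame is \emph{weakly successful} if every nonalgebraic $1$-type over a countable model is represented by such a triple. The next corollary answers the first part of \cite[Question 1.2]{bv} for the frames $\mathfrak{s}$.

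\begin{cor}\label{weakly-succ}
If $K$ is an $\omega$-stable, $\aleph_0$-tame atomic class with amalgamation, then $\mathfrak{s}$ is weakly successful.
\end{cor}
\begin{proof}
By Theorem \ref{char-thm}, $K$ is $2$-good. Given $\tp(a/M)$, let $N$ be prime over $Ma$, and consider an amalgam with $a \nf_M M'$. Let $\bc \in N$, let $\bb \in M$ be such that $a\bb$ isolates $\tp(\bc/Ma)$, and let $\bd \in M'$. Any $\bd' \in M$ with $\bd' \equiv_{a\bb} \bd$ has $\bd' \equiv_{\bc} \bd$. Hence $N \nf_M M'$. So the type of $N \cup M'$ is the same in all such amalgams, and this set is a $2$-crown. Any two of the amalgams contain the prime model over it, and we amalgamate them over that model.
\end{proof}

\subsection{Categoricity}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Let $K$ be the atomic class of $\psi$. As $K$ has no maximal models, every model has arbitrarily large extensions, and by Morley's theorem $K$ has a countable blueprint $E$. Every model of size less than $\aleph_\omega$ has an extension of size $\mu$, which by categoricity is isomorphic to $E(\mu)$. By Theorem \ref{char-thm}, $K$ is excellent. Now apply Fact \ref{shelah}.(2).
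\end{proof}

Completeness can be dropped if we ask for extensions in every countable fragment.

\begin{cor}
Let $\psi \in \Lw$. Assume that for every countable fragment, every infinite model of $\psi$ has a proper extension that is elementary for that fragment. If $\psi$ is categorical in some $\mu \ge \aleph_\omega$, then it is categorical in every uncountable cardinal.
\end{cor}
\begin{proof}
The sentence has arbitrarily large models, so its model of size $\mu$ is an Ehrenfeucht-Mostowski model over a dense order without endpoints. This model is $L_{\infty,\omega}$-equivalent to the one over $\mathbb{Q}$, so it satisfies a complete sentence $\psi^*$ of $\Lw$. Take a countable fragment containing $\psi$, $\psi^*$, and the formulas defining the atomic class of $\psi^*$. Every infinite model of $\psi$ has an extension of size $\mu$ that is elementary for this fragment, so it satisfies $\psi^*$. Thus $\psi$ and $\psi^*$ have the same infinite models, $\psi^*$ has no maximal models, and Theorem \ref{main-thm} applies.
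\end{proof}

\subsection{Conclusion}

We collect what follows in ZFC from categoricity in one cardinal.

\begin{cor}
Let $K$ be an atomic class with no maximal models that is categorical in some $\mu \ge \aleph_\omega$. Then:
\begin{enumerate}
\item $K$ is excellent and categorical in every uncountable cardinal.
\item $K$ is $\omega$-stable, has amalgamation, and is $\aleph_0$-tame.
\item Nonsplitting is a weakly successful good $\aleph_0$-frame on $K$, and it extends to a good frame on all models of $K$.
\end{enumerate}
\end{cor}
\begin{proof} \
\begin{enumerate}
\item By the proof of Theorem \ref{main-thm}.
\item By (1) and Theorem \ref{char-thm}.
\item By (2), Corollary \ref{weakly-succ}, and Fact \ref{bv-fact}. \qedhere
\end{enumerate}
\end{proof}

\begin{thebibliography}{BHH+14}

\bibitem[Bal09]{baldwin} J.~T. Baldwin, \emph{Categoricity}, University Lecture Series, vol.~50, American Mathematical Society, 2009.

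\bibitem[BHH+14]{bhhkk} M.~Bays, B.~Hart, T.~Hyttinen, M.~Kes\"al\"a, and J.~Kirby, \emph{Quasiminimal structures and excellence}, Bull. London Math. Soc. \textbf{46} (2014), 155--163.

\bibitem[BK09]{bk} J.~T. Baldwin and A.~Kolesnikov, \emph{Categoricity, amalgamation, and tameness}, Israel J. Math. \textbf{170} (2009), 411--443.

\bibitem[BLS24]{bls} J.~T. Baldwin, M.~C. Laskowski, and S.~Shelah, \emph{When does $\aleph_1$-categoricity imply $\omega$-stability?}, Model Theory \textbf{3} (2024), 801--823.

\bibitem[BV17]{bv} W.~Boney and S.~Vasey, \emph{Tameness and frames revisited}, J. Symbolic Logic \textbf{82} (2017), 995--1021.

\bibitem[HS90]{hs} B.~Hart and S.~Shelah, \emph{Categoricity over $P$ for first order $T$ or categoricity for $\phi \in L_{\omega_1\omega}$ can stop at $\aleph_k$ while holding for $\aleph_0, \ldots, \aleph_{k-1}$}, Israel J. Math. \textbf{70} (1990), 219--235.

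\bibitem[Ope26a]{oai-ch} OpenAI, \emph{A CH obstruction to a prescribed categoricity threshold}, preprint, 2026, \url{github.com/openai/math}.

\bibitem[Ope26b]{oai-ev} OpenAI, \emph{Eventual categoricity for abstract elementary classes}, preprint, 2026, \url{github.com/openai/math}.

\bibitem[Poi83]{poizat} B.~Poizat, \emph{Paires de structures stables}, J. Symbolic Logic \textbf{48} (1983), 239--249.

\bibitem[She83a]{sh87a} S.~Shelah, \emph{Classification theory for non-elementary classes I: The number of uncountable models of $\psi \in L_{\omega_1,\omega}$. Part A}, Israel J. Math. \textbf{46} (1983), 212--240.

\bibitem[She83b]{sh87b} S.~Shelah, \emph{Classification theory for non-elementary classes I: The number of uncountable models of $\psi \in L_{\omega_1,\omega}$. Part B}, Israel J. Math. \textbf{46} (1983), 241--273.

\bibitem[She09]{shbook} S.~Shelah, \emph{Classification theory for abstract elementary classes}, Studies in Logic, vol.~18, College Publications, 2009.

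\bibitem[SV99]{shvi} S.~Shelah and A.~Villaveces, \emph{Toward categoricity for classes with no maximal models}, Ann. Pure Appl. Logic \textbf{97} (1999), 1--25.

\bibitem[SV18]{aleph0} S.~Shelah and S.~Vasey, \emph{Abstract elementary classes stable in $\aleph_0$}, Ann. Pure Appl. Logic \textbf{169} (2018), 565--587.

\bibitem[SV24]{multidim} S.~Shelah and S.~Vasey, \emph{Categoricity and multidimensional diagrams}, J. Eur. Math. Soc. \textbf{26} (2024), 2301--2372.

\bibitem[Vas20]{two-frames} S.~Vasey, \emph{Tameness from two successive good frames}, Israel J. Math. \textbf{235} (2020), 465--500.

\end{thebibliography}

\end{document}
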